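# A sextic lower bound for the Hilbert number and superquadratic growth in the Smale–Pugh problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct planar polynomial vector fields of degree $n$ with at least $cn^6$ nested limit cycles. The best previous bound was of order $n^4$. We also show that the Abel equation $x'=A(t)x^3+B(t)x^2$ with trigonometric coefficients of degree $m$ can have more than $m^{2.618}$ limit cycles for large $m$. The best previous bound was $4m-1$. Finally, a polynomial upper bound in either problem would imply the real $\tau$-conjecture, and hence $\mathrm{VP}\ne\mathrm{VNP}$.

## 1. Introduction

Let $H(n)$ be the supremum of the number of limit cycles of real planar polynomial vector fields of degree at most $n$. Let $\mathcal A(m)$ be the supremum of the number of isolated $2\pi$-periodic solutions of

$$x'=A(t)x^3+B(t)x^2, \tag{1}$$

where $A,B$ are real trigonometric polynomials of degree at most $m$. Estimating $H(n)$ is the second part of Hilbert's 16th problem, and Smale's 13th problem [S] asks whether $H(n)$ is polynomially bounded. Estimating $\mathcal A(m)$ is the Smale–Pugh problem.

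**Known results.** Yu, Huang and Liu [YHL] proved $\mathcal A(1)=3$. Lins Neto [LN] proved $\mathcal A(m)\ge m$, and Huang, Torregrosa and Villadelprat [HTV] proved $\mathcal A(m)\ge 4m-1$. This is the best bound I know of; see also [LH].

For $H(n)$, the successive lower bounds have orders $n^2\log n$ (Christopher–Lloyd [CL]), $n^2\log^2n$ (Qin–Sun [QS]), $n^{2.221}$ (Liu–Qin–Sun [LQS]) and $n^4$ (Lundberg [Lu]). Gasull suggested that $H(n)=O(n^4)$ might hold; see [G, p. 1348] and the discussion in [Lu]. Finiteness of $H(n)$ has been announced in [O], and is not used here.

**Theorem 1.** There is $c>0$ such that, for all sufficiently large $n$, some planar polynomial vector field of degree at most $n$ has at least $cn^6$ nested limit cycles. In particular, $H(n)=O(n^4)$ is false.

**Theorem 2.** For every $\gamma<\frac{3+\sqrt5}{2}=2.6180\ldots$, we have $\mathcal A(m)\ge m^\gamma$ for all sufficiently large $m$.

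Koiran's *real $\tau$-conjecture* concerns nonzero real polynomials

$$f=\sum_{i=1}^k\prod_{j=1}^r f_{ij}, \tag{2}$$

where each $f_{ij}\in\mathbb R[x]$ has at most $s$ monomials. It asserts that the number of distinct real zeros of $f$ is bounded by a polynomial in $krs$. It implies that the permanent has no polynomial-size constant-free arithmetic circuits [K], and in fact that $\mathrm{VP}\neq\mathrm{VNP}$ over $\mathbb C$ [T].

**Theorem 3.** If $H(n)$ or $\mathcal A(m)$ is polynomially bounded, then the real $\tau$-conjecture holds. Thus a positive answer to Smale's 13th problem implies $\mathrm{VP}\ne\mathrm{VNP}$.

We do not decide whether polynomial bounds exist, and we do not claim that our exponents are sharp.

**Method and credit.** A high power of a *real* algebraic function can be produced in a return map at a cost in degree that does not depend on the exponent. Such a power does not oscillate. However, the sum of the powers over all branches, real and complex, can lie in a space of small dimension. Subtracting the real branches from this trace leaves a high power of a *complex* branch, which oscillates rapidly.

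From [Lu] we take the idea of a complex root that swings back and forth at many scales, and the shear that lowers the degree in §3.2. Concentrating a perturbation near an algebraic curve appears in [DT]. Long compositions of one-dimensional maps are used in [LQS]. Multiplication by means of commutators is in the spirit of [BC].

**Conventions.** A function *has $Z$ sign changes* if it takes values of alternating strict signs at $Z+1$ increasing points. If $\Pi$ is an analytic return map on an interval and $\Pi-\mathrm{id}$ has $Z$ sign changes, then there are at least $Z$ limit cycles. This condition survives uniformly small changes of $\Pi$. In counts of degrees and lengths, $C$ and the constants in $O(\cdot)$ are absolute unless indicated.

We use the following consequence of Gronwall's inequality and dominated convergence.

> **(G)** Consider scalar differential equations near a compact family of solutions of a limit equation. Suppose their right sides are uniformly bounded and uniformly Lipschitz in the unknown. Suppose also that, at almost every time, they converge to the limit right side uniformly in the unknown. Then the corresponding solutions converge uniformly.

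## 2. A trace identity with cubically many sign changes

Fix an integer $D\ge2$. For $q>2$ put $b_j=q^j$ and

$$M(t)=\prod_{j=1}^D(t-b_j),\qquad N(t)=\prod_{j=1}^D(t-2b_j),$$

$$Q_1(t,h)=t^2N(t)+hM(t),\qquad \Gamma(t)=\left(\frac{t^D}{M(t)}\right)^{D}.$$

**Lemma 4.** For sufficiently large $q$ the following hold.

1. For $h\ge0$, the nonzero real roots of $Q_1(\cdot,h)$ are $D$ simple roots $t_j(h)\in(b_j,2b_j]$. For $h>0$, the other two roots are $a(h)$ and $\overline{a(h)}$, with $\operatorname{Im}a(h)>0$.
2. There is a real polynomial $p$ of degree at most $D$ such that, for $h>0$,
$$\Psi(h):=p(h)-\sum_{j=1}^D\Gamma(t_j(h))=2\operatorname{Re}\Gamma(a(h)). \tag{3}$$
3. $\Psi$ has at least $D^2(D-1)/32-2D$ sign changes on $(0,\infty)$.

*Proof.* (1) The equation $Q_1=0$ is equivalent to $R(t)=h$, where $R=-t^2N/M$. On the real line, $R$ is positive exactly on the intervals $(b_j,2b_j)$. On the $j$th interval,

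$$\frac{tR'}R=2+\sum_{l=1}^D\frac{tb_l}{(t-b_l)(t-2b_l)}.$$

The term $l=j$ is at most $-4$, and the other terms tend uniformly to zero as $q\to\infty$. So for large $q$ we have $R'<0$ there, and $R$ decreases from $+\infty$ to its simple zero $2b_j$. Since $Q_1$ has degree $D+2$ in $t$, the claim follows.

(2) Let $p(h)$ be the sum of $\Gamma$ over all roots of $Q_1(\cdot,h)$. By symmetry in the roots, $p$ is a real rational function. The polynomial $Q_1$ is monic in $t$, and $Q_1(b_j,h)=b_j^2N(b_j)\ne0$. Hence $p$ has no finite poles.

As $h\to\infty$, two roots tend to infinity, where $\Gamma\to1$. The other roots tend to the $b_j$, and at these roots $1/M=-h/(t^2N)=O(h)$. Thus $\deg p\le D$.

(3) Taking arguments in $(0,\pi)$, define the continuous function

$$\Theta(h)=\sum_{l=1}^D\bigl(\arg(a(h)-b_l)-\arg a(h)\bigr).$$

Then $\Psi=2|\Gamma(a)|\cos(D\Theta)$. As $q\to\infty$, locally uniformly for $\operatorname{Im}u>0$,

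$$\frac{R(q^ju)}{2^{D-j}q^{2j}}\to-\frac{u^2(u-2)}{u-1},\qquad \frac{R(q^{j+1/2}u)}{2^{D-j}q^{2j+1}}\to-u^2.$$

The first limit equals $9/4$ at $u_0=(1+i\sqrt{23})/4$, because

$$u^2(u-2)+\tfrac94(u-1)=(u-\tfrac32)(u^2-\tfrac12u+\tfrac32).$$

Put $h_j=\frac94\,2^{D-j}q^{2j}$ and $h_j'=2^{D-j}q^{2j+1}$. For large $q$, the intervals $[h_j,h_j']$ are disjoint. By Hurwitz's theorem,

$$a(h_j)/q^j\to u_0,\qquad a(h_j')/q^{j+1/2}\to i.$$

We have $\arg u_0=\pi/2-\alpha$, where $\alpha=\arcsin(1/\sqrt{24})>1/5$. Therefore

$$\Theta(h_j)\to(D-j)\left(\tfrac\pi2+\alpha\right)+\arg(u_0-1)-\arg u_0,\qquad \Theta(h_j')\to(D-j)\tfrac\pi2 .$$

Since $\arg(u_0-1)>\arg u_0$, we get $\Theta(h_j)-\Theta(h_j')>(D-j)/5$ for large $q$. So $\cos(D\Theta)$ has at least $D(D-j)/(5\pi)-2$ sign changes on $[h_j,h_j']$. Sum over $j$ and use $10\pi<32$. ∎

The function $\Gamma$ has degree $D^2$, but its logarithmic derivative has degree $O(D)$. Only the logarithmic derivative will enter the vector field.

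## 3. Proof of Theorem 1

### 3.1. Exponential integrals in a return map

Let $\Omega$ be a closed annulus with coordinates $\theta\in\mathbb R/2\pi\mathbb Z$ and $h\in[0,\bar h]$. Let $Q,\Lambda,w$ be real analytic near $\Omega$. Suppose that $\{Q=0\}\cap\Omega$ consists of finitely many disjoint arcs $z_i(h)=(\theta_i(h),h)$, $0\le h\le\bar h$, on which $\partial_\theta Q\ne0$. Write

$$\sigma_i=\operatorname{sgn}\partial_\theta Q(z_i),\qquad \Lambda_i=\Lambda\circ z_i,\qquad w_i=w\circ z_i.$$

**Proposition 5.** Suppose that

$$\Phi(h)=\sum_i\sigma_iw_i(0)\exp\int_0^h\Lambda_i(\xi)\,d\xi$$

has $Z$ sign changes on a compact interval $J\subset(0,\bar h)$. Then there are $K>\max_\Omega\Lambda$ and $s,\varepsilon,\delta>0$ such that the foliation

$$dh=\left(\frac{s\,h\sin2\varphi}{1+h(K-\Lambda)}+\varepsilon w\right)d\varphi,\qquad \varphi=\arctan\frac Q\delta, \tag{4}$$

has an analytic return map $\Pi$ around $\Omega$, defined for $h\in J$, for which $\Pi-\mathrm{id}$ has $Z$ sign changes.

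*Proof.* **Step 1: the limit equations.** For each $i$ consider

$$\frac{dh}{d\varphi}=\frac{s\,h\sin2\varphi}{1+h(K-\Lambda_i(h))}+\varepsilon w_i(h). \tag{5}$$

Let $T_i$ be its transition map from $\varphi=-\sigma_i\pi/2$ to $\varphi=\sigma_i\pi/2$. Put

$$\kappa_i(h)=h\exp\left(Kh-\int_0^h\Lambda_i\right).$$

Then $\kappa_i'>0$, $\kappa_i'(0)=1$, and $\kappa_i/\kappa_i'=h/(1+h(K-\Lambda_i))$. Along solutions of (5),

$$\frac d{d\varphi}\left(e^{s\cos^2\varphi}\kappa_i(h)\right)=\varepsilon e^{s\cos^2\varphi}w_i(h)\kappa_i'(h).$$

For $\varepsilon=0$, the solution starting at $h$ is

$$h_i(\varphi)=\kappa_i^{-1}\bigl(e^{-s\cos^2\varphi}\kappa_i(h)\bigr)\in(0,h],$$

and it ends at $h$. Hence, for fixed $K$ and $s$, we have $T_i=\mathrm{id}+\varepsilon m_i+O(\varepsilon^2)$ near $J$, where

$$m_i(h)=\frac{\sigma_i}{\kappa_i'(h)}\int_{-\pi/2}^{\pi/2}e^{s\cos^2\varphi}\,(w_i\kappa_i')(h_i(\varphi))\,d\varphi .$$

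Let $I_s=\int_{-\pi/2}^{\pi/2}e^{s\cos^2\varphi}d\varphi$. As $s\to\infty$, the probability measure $I_s^{-1}e^{s\cos^2\varphi}d\varphi$ concentrates on $|\varphi|\le\pi/4$, where $h_i(\varphi)\to0$ uniformly. Thus

$$\frac{m_i(h)}{I_s}\to\frac{\sigma_iw_i(0)}{\kappa_i'(h)}=\frac{\sigma_iw_i(0)\,e^{-Kh}}{1+h(K-\Lambda_i(h))}\exp\int_0^h\Lambda_i .$$

Consequently, for $h\in J$,

$$\lim_{K\to\infty}\ \lim_{s\to\infty}\ \frac{Khe^{Kh}}{I_s}\sum_im_i(h)=\Phi(h).$$

Let $T$ be the composition of the $T_i$ in their cyclic order, so that $T=\mathrm{id}+\varepsilon\sum m_i+O(\varepsilon^2)$. Choose $K$ large, then $s$ large, then $\varepsilon$ small. Then $T-\mathrm{id}$ has $Z$ sign changes on $J$, and all the solutions involved stay in a compact subset of $(0,\bar h)$.

**Step 2: the limit $\delta\to0$.** Fix $\rho>0$ so small that $\{|Q|\le\rho\}$ is a disjoint union of strips about the arcs, each with coordinates $(Q,h)\in[-\rho,\rho]\times[0,\bar h]$.

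In the $i$th strip, (4) is a regular differential equation for $h$ as a function of $\varphi$, with $|\varphi|\le\arctan(\rho/\delta)$. It differs from (5) only in that $\Lambda$ and $w$ are evaluated at $Q=\delta\tan\varphi$ instead of $Q=0$. By (G), the transition across the strip converges uniformly to $T_i$.

Outside the strips,

$$d\varphi=\frac{\delta\,dQ}{Q^2+\delta^2}=O(\delta).$$

There the leaves are graphs with $dh/d\theta=O(\delta)$, so the transitions between consecutive strips tend to the identity.

Take the entry boundary of the first strip as a section. Its return map converges uniformly to $T$ on $J$, so any sufficiently small $\delta$ works. ∎

### 3.2. The polynomial vector field

Fix the data of Lemma 4. Choose $\bar h$ so that the sign changes counted there lie in $(0,\bar h)$. Put

$$e_j=3b_D+j\quad(0\le j\le D),\qquad Q_2(t)=\prod_{j=0}^D(t-e_j),\qquad Q=Q_1Q_2.$$

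In the $(t,v)$-plane define

$$h=\frac{(t-e_D-1)^2+v^2-e_D^2}{\tau}.$$

Take $\tau>0$ so small that $\Omega=\{0\le h\le\bar h\}$ lies in $t>0$. Let $\theta$ be the polar angle about its centre. Below, $\partial_t$ is taken at fixed $h$.

The zero set of $Q$ in $\Omega$ is given by $t=t_j(h)$ and $t=e_j$. Each of these $2D+1$ equations defines two arcs, one with $v>0$ and one with $v<0$. On all these arcs, $\partial_\theta Q=-v\,\partial_tQ\ne0$.

Define

$$\Lambda_{\mathrm n}=D\,(tM'-DM)\,Q_2+(t-e_0)\,Q_1,\qquad \Lambda_{\mathrm d}=t\,(\partial_tQ_1)\,Q_2+(1+h)\,Q_1,$$

$$\Lambda=\frac{\Lambda_{\mathrm n}\Lambda_{\mathrm d}}{\Lambda_{\mathrm d}^2+Q^2}.$$

The polynomial $\Lambda_{\mathrm d}$ does not vanish on the arcs, so $\Lambda$ is analytic near $\Omega$. On $t=t_j(h)$ we have $t_j'=-M/\partial_tQ_1$, and hence

$$\Lambda=\frac{D(tM'-DM)}{t\,\partial_tQ_1}=\frac d{dh}\log|\Gamma(t_j(h))|.$$

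On $t=e_j$ we have $\Lambda=j/(1+h)$. The exponentials in Proposition 5 are therefore

$$\frac{\Gamma(t_j(h))}{\Gamma(2b_j)}\quad(1\le j\le D),\qquad (1+h)^j\quad(0\le j\le D).$$

By (3), $\Psi$ is a linear combination of these functions.

Take $w=v\,w_0(t)$. Each pair of arcs contributes to $\Phi$ with coefficient $-2|v|\operatorname{sgn}(\partial_tQ)\,w_0(t)$, evaluated at $h=0$. By interpolation at the $2D+1$ points $2b_j$ and $e_j$, there is a polynomial $w_0$ of degree at most $2D$ for which $\Phi=\Psi$.

Apply Proposition 5. Since $\sin2\varphi=2\delta Q/(Q^2+\delta^2)$, equation (4) is rational in $(t,v)$, with denominators that do not vanish on $\Omega$. It is built by a fixed number of operations from polynomials of degree $O(D)$ in $t$ and $O(1)$ in $v$. Clearing denominators gives a polynomial vector field

$$\dot t=F_1(t,v),\quad \dot v=F_2(t,v),\qquad \deg_tF_\nu=O(D),\quad \deg_vF_\nu=O(1), \tag{6}$$

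for which $\Pi-\mathrm{id}$ has at least $D^2(D-1)/32-2D$ sign changes.

It remains to lower the total degree by Lundberg's shear. Let $r=\lceil\sqrt D\rceil$ and $\mu>0$, and put

$$x=t,\qquad y=t^r+\mu v.$$

In $F_\nu$, replace each monomial $t^{rj+i}v^l$, where $0\le i<r$, by

$$x^iy^j\left(\frac{y-x^r}\mu\right)^l.$$

The resulting polynomial $F_\nu^\sharp(x,y)$ has total degree $O(\sqrt D)$. So does the vector field

$$\dot x=F_1^\sharp,\qquad \dot y=rx^{r-1}F_1^\sharp+\mu F_2^\sharp. \tag{7}$$

In the coordinates $(t,v)$, this field is $\dot t=F_1^\sharp$, $\dot v=F_2^\sharp$, and the substituted monomials are $t^i(t^r+\mu v)^jv^l$. Thus (7) converges to (6) in $C^1$ near $\Omega$ as $\mu\to0$.

For small $\mu$ the sign changes persist. The resulting limit cycles go once around the annulus, so they are nested. We have obtained at least $D^2(D-1)/32-2D$ limit cycles in degree at most $C\sqrt D$. Taking $D=\lfloor(n/C)^2\rfloor$ proves Theorem 1. ∎

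## 4. Abel equations realize elementary compositions

A *letter* is $\exp$, $\log$, or a real Möbius map restricted to an open interval that does not contain its pole. A *word* is a composition of letters. Its domain is an interval, on which it is analytic and strictly monotone. Power maps on $(0,\infty)$ are words of three letters.

**Proposition 6.** Let $W$ be an increasing word of $n$ letters such that $W-\mathrm{id}$ has $Z$ sign changes. Then some equation (1) of degree $O(n)$ has at least $Z$ limit cycles in $x>0$.

*Proof.* **Step 1: impulses.** For $g>0$ and $p\in\mathbb R$, consider

$$g^2\psi''(\eta)+(p+e^\eta)\psi(\eta)=0. \tag{8}$$

Let $T_{g,p}(\eta)$ be the next zero of a nontrivial solution that vanishes at $\eta$. By Sturm's theorems, $T_{g,p}$ is an increasing homeomorphism of $\mathbb R$ onto an interval. Put $T_{-g,p}=T_{g,p}^{-1}$. We call all these maps *impulses*.

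Between two consecutive zeros, define $\varphi$ by $\tan\varphi=-g\psi'/\psi$. Then $\varphi$ goes from $-\pi/2$ to $\pi/2$, and

$$g\varphi'=\Delta:=\sin^2\varphi+(p+e^\eta)\cos^2\varphi.$$

Initially $\Delta=1$. At a first zero of $\Delta$ we would have $\varphi'=0$, and hence $\Delta'=e^\eta\cos^2\varphi>0$, which is impossible. So $\Delta>0$ throughout. Therefore $T_{g,p}$ is the transition map of

$$\frac{d\eta}{d\varphi}=\frac g{\sin^2\varphi+(p+e^\eta)\cos^2\varphi},\qquad -\frac\pi2\le\varphi\le\frac\pi2, \tag{9}$$

along solutions on which the denominator is positive. The symmetry $\varphi\mapsto-\varphi$ gives the same statement for $g<0$.

**Step 2: letters are limits of impulses.** Call a family of increasing maps *realizable* if each member is a locally uniform limit of compositions of a bounded number of impulses, with one bound for the whole family. This property is preserved by inversion, by composition of boundedly many factors, and by locally uniform limits.

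Translations are realizable. Indeed, for $a>0$ take $g=a\sqrt p/\pi$ and let $p\to\infty$. Equation (8) gives $T_{g,p}(\eta)\to\eta+a$.

Next take $g=1$ and $p=-\nu^2/4$, with $\nu\ge0$. The solutions of (8) are combinations of the Bessel functions $J_\nu$ and $Y_\nu$, evaluated at $2e^{\eta/2}$. The solution that vanishes at a very negative $\eta$ is $J_\nu+\varrho Y_\nu$, where $\varrho=-(J_\nu/Y_\nu)(2e^{\eta/2})$. As $\eta\to-\infty$, the standard asymptotics give $\varrho\sim\mathrm{const}\cdot e^{\nu\eta}$ if $\nu>0$, and $\varrho\sim-\pi/\eta$ if $\nu=0$.

Let $\eta_\nu$ correspond to the first positive zero of $J_\nu$. By Sturm separation, $J_\nu+\varrho Y_\nu$ has no zero other than $\eta$ in $(-\infty,\eta_\nu]$. By the implicit function theorem it has exactly one zero near $\eta_\nu$, and the displacement of this zero is asymptotic to a nonzero multiple of $\varrho$. Hence $S_\nu=T_{1,-\nu^2/4}-\eta_\nu$ satisfies, as $\eta\to-\infty$,

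$$S_\nu(\eta)\sim c_\nu e^{\nu\eta}\quad(\nu>0),\qquad S_0(\eta)\sim-c_0/\eta,$$

with positive constants $c_\nu$. For $\nu>0$ and $L\to\infty$,

$$S_1^{-1}(S_\nu(\eta-L))+\nu L-\log(c_\nu/c_1)\to\nu\eta.$$

So increasing affine maps are realizable. Furthermore,

$$e^LS_1(\eta-L)/c_1\to e^\eta,\qquad LS_0(L\eta)/c_0\to-1/\eta\quad(\eta<0).$$

Taking inverses and compositions, we realize $\exp$, $\log$ and all increasing Möbius letters.

In an increasing word we may change the signs of the intermediate values so that every factor is increasing. The only new factors are $-e^{-x}=-1/e^x$ and $-\log(-x)=\log(-1/x)$, which are realizable. Thus some composition of $N=O(n)$ impulses $T_{g_j,p_j}$, applied in the order $j=0,\dots,N-1$, approximates $W$ well enough to keep its $Z$ sign changes.

**Step 3: impulses are limits of Abel equations.** Let $\tau_j=2\pi j/N$. Choose trigonometric polynomials $g,p$ of degree at most $N$ with $g(\tau_j)=g_j$ and $p(\tau_j)=p_j$. Put

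$$P=\sin^2(Nt/2)+\delta^2p(t),\qquad G=\tfrac N2\,\delta\,g(t),$$

and consider the following equation, whose degree is at most $2N$:

$$x'=PG\,x^3-(P'+G)\,x^2.$$

The substitution $x=1/(P+\delta^2e^\eta)$ turns it into $\eta'=G/(P+\delta^2e^\eta)$. On $|t-\tau_j|\le\pi/N$, change time by $\tan(N(t-\tau_j)/2)=\delta\tan\varphi$. This gives

$$\frac{d\eta}{d\varphi}=\frac{g(t)}{\sin^2\varphi+(p(t)+e^\eta)(\cos^2\varphi+\delta^2\sin^2\varphi)}.$$

The denominator is a positive multiple of $1/x$.

As $\delta\to0$, we have $t\to\tau_j$ locally uniformly in $|\varphi|<\pi/2$. So the numerator converges boundedly to $g_j$. For bounded $\eta$, the denominator converges uniformly to that of (9) with $p=p_j$, because the factor multiplying $p(t)$ is small near $\varphi=\pm\pi/2$.

By (G), the period map in the coordinate $\eta$ converges to the composition of the impulses, uniformly on compact subsets of its domain. Along these solutions $x$ stays finite and positive. A sufficiently small $\delta$ gives the result. ∎

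## 5. A calculus of displacement functions

Let $U\subset\mathbb R$ be open, not necessarily connected. Convergence on a compact set now means uniform convergence of every derivative. A *chart* on $U$ is a smooth, strictly monotone map with nonvanishing derivative. For integers $n\ge1$ we make two definitions.

- A chart $G$ has $\ell(G)\le n$ if, on each compact subset of $U$, it is a limit of words of at most $n$ letters.
- A smooth function $f$ has $\operatorname{cost}(f)\le n$ if, on each compact subset of $U$, there are words $F_\varepsilon$ of at most $n$ letters, for all small $\varepsilon\neq0$, such that $(F_\varepsilon-\mathrm{id})/\varepsilon\to f$ as $\varepsilon\to0$.

Both bounds pass to limits, by a diagonal argument. Also $\ell(G^{-1})=\ell(G)$ and $\ell(G_1\circ G_2)\le\ell(G_1)+\ell(G_2)$.

Applying Proposition 6 to $F_\varepsilon$ for small $\varepsilon>0$ gives the following.

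**Corollary 7.** If $f$ has $Z$ sign changes and $\operatorname{cost}(f)\le n$, then some equation (1) of degree $O(n)$ has at least $Z$ limit cycles in $x>0$.

**Lemma 8.** There is an absolute constant $C$ with the following properties. Here $a,b,\lambda$ are real, $G$ is a chart, and $I$ is a bounded open interval.

1. $\operatorname{cost}(af+bg)\le\operatorname{cost}(f)+\operatorname{cost}(g)$, and $\operatorname{cost}(e^{\lambda x})\le C$.
2. $\operatorname{cost}(fg)\le C(\operatorname{cost}(f)+\operatorname{cost}(g))$.
3. $\operatorname{cost}(f\circ G)\le C(\operatorname{cost}(f)+\ell(G))$.
4. If $f$ is defined on $I$, its extension by zero to $\mathbb R\setminus\partial I$ has cost at most $C\operatorname{cost}(f)$.
5. If $G$ is an increasing diffeomorphism of $I$ onto itself, its extension $\hat G$ by the identity to $\mathbb R\setminus\partial I$ has $\ell(\hat G)\le C\ell(G)$.

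*Proof.* (1) For linear combinations, compose the two families of words at the parameters $a\varepsilon$ and $b\varepsilon$.

Write $G^*f=(f\circ G)/G'$. Conjugating $F_\varepsilon$ by words that approximate $G$, and passing to the limit, gives

$$\operatorname{cost}(G^*f)\le\operatorname{cost}(f)+2\ell(G). \tag{10}$$

Translations show that $\operatorname{cost}(1)=1$. For $\lambda\ne0$, we have $e^{\lambda x}=G^*1$ with $G=-e^{-\lambda x}/\lambda$.

(2) If $F_\varepsilon$ represents $f$, then

$$[f,g]:=fg'-f'g=\lim_{\varepsilon\to0}\frac{F_\varepsilon^*g-g}\varepsilon .$$

So $\operatorname{cost}([f,g])\le2\operatorname{cost}(f)+2\operatorname{cost}(g)$. Now

$$[e^{(\sigma-\lambda)x},[e^{\lambda x},f]]=e^{\sigma x}(\partial_x+2\lambda-\sigma)(\partial_x-\lambda)f.$$

The second difference of this expression over $\lambda=-1,0,1$ is $-4e^{\sigma x}f$. Thus multiplication by $e^{\sigma x}$ increases cost by at most a constant factor. Finally,

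$$2e^xfg=[f,e^xg]-[e^xf,g].$$

(3) Use (2), (10) and the identity $f\circ G=G^*\bigl(f\cdot(G^{-1})^*1\bigr)$.

(4) For $r>0$ and $L\to\infty$, the words

$$L^{-1}\log\bigl((1+e^{Lx})^r-1\bigr)$$

converge to $x$ on $x<0$ and to $rx$ on $x>0$. Hence an increasing piecewise linear (PL) homeomorphism with boundedly many corners has bounded $\ell$ away from its corners.

The indicator $1_I$ has bounded cost on $\mathbb R\setminus\partial I$. Indeed, it is the limit of $G^*1$, where $G$ is PL with slope $1$ on $I$ and slope $L\to\infty$ outside $I$.

Fix a compact set $J\subset\mathbb R\setminus\partial I$. Choose closed intervals $I_1,I_2$ with

$$J\cap I\subset\operatorname{int}I_1,\qquad I_1\subset\operatorname{int}I_2,\qquad I_2\subset I.$$

Let $b$ be an increasing PL homeomorphism which is the identity on $I_2$, has corners only at $\partial I_2$, and maps $J$ into $I$. Near $J$, the extension of $f$ equals $1_I\cdot(f\circ b)$. Apply (2) and (3).

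(5) Keep $J,I_1,I_2,b$ as above. Choose $x_0\in I_1$ and put $y_0=G(x_0)$. Let $\tau_\varepsilon$ be a PL homeomorphism with four corners, equal to the identity outside $G(I_2)$ and to $y_0+\varepsilon(y-y_0)$ on $G(I_1)$. The map

$$b^{-1}\circ G^{-1}\circ\tau_\varepsilon\circ G\circ b$$

is the identity near $J\setminus I$. Near $J\cap I$ it equals

$$x_0+\varepsilon\,\frac{G(x)-y_0}{G'(x_0)}+O(\varepsilon^2).$$

Follow it by a second PL homeomorphism with four corners. Choose this one to be the identity outside $I$, and to equal $y_0+G'(x_0)(x-x_0)/\varepsilon$ on the small interval that this formula maps onto $G(I_2)$. For small $\varepsilon>0$ the images of $J$ meet no corners, and the composition converges to $\hat G$ on $J$. Hence $\ell(\hat G)\le2\ell(G)+O(1)$. ∎

In particular, on $x>0$ each monomial $x^j=e^{j\log x}$ has cost bounded independently of $j$.

## 6. Proof of Theorem 2

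Use the coordinate $x=\sin^2\theta$, with $0<\theta<\pi/2$. Let $k\ge1$ be an integer and let $D$ be a power of two. Define $E(k,D)$ to be the least $n$ such that every function

$$f=\sum_{l=0}^kp_l\cos(2lD\theta) \tag{11}$$

has cost at most $n$, as a function of $x$, on the complement of some finite subset of $(0,1)$. Since $f$ is a polynomial in $x$ of degree at most $kD$,

$$E(k,D)\le CkD. \tag{12}$$

**Lemma 9.** If $d\ge2$ is a power of two and $d^2\le D$, then

$$E(k,D)\le C\bigl(kd+d\log d+E(kD/d^2,\,d)\bigr).$$

*Proof.* Put $\beta=\pi/(2d)$ and $\theta_j=2j\beta$ for $0\le j<d$. Divide $(0,\pi/2)$ into the $d$ cells $(i\beta,(i+1)\beta)$. Each cell has exactly one endpoint of the form $\theta_j$. Define an increasing diffeomorphism $\theta\mapsto\vartheta$ of that cell onto itself by

$$\sin(\vartheta-\theta_j)=\sin\beta\,\sin\bigl(d(\theta-\theta_j)\bigr).$$

Let $\chi:\sin^2\theta\mapsto\sin^2\vartheta$ be the resulting chart on the union of the cells.

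*The length of $\chi$.* On each open quadrant, $\sin^2\phi$ and $\tan\phi$ are related by a word of bounded length, and rotations act on $\tan\phi$ by Möbius maps. Hence

$$\sin^2\phi\mapsto\sin^2(\phi-\theta_j) \tag{13}$$

is a word of bounded length on any interval where $\phi$ and $\phi-\theta_j$ both avoid $\frac\pi2\mathbb Z$. For $0<\phi<\pi/4$, the doubling map

$$\sin^2\phi\mapsto\sin^22\phi=1-(1-2\sin^2\phi)^2$$

is also a word of bounded length. So $\chi$ is a word of length $O(\log d)$ on each cell. Composing the $d$ extensions given by Lemma 8(5), we get $\ell(\chi)=O(d\log d)$.

*The trace identity.* Let $T_N$ denote the Chebyshev polynomial, and put

$$F=\sum_{l=0}^kp_lT_{2lD/d},\qquad u_i(\vartheta)=\frac{\sin(\vartheta-\theta_i)}{\sin\beta}.$$

The integer $D/d$ is even, so $T_{2lD/d}(\sin\phi)=\cos(2lD\phi/d)$. On a cell adjacent to $\theta_j$ it follows that $f=F(u_j(\vartheta))$. On that cell $|u_j|<1$, while $|u_i|>1$ for $i\ne j$. Thus, on all cells,

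$$f=\sum_{i=0}^{d-1}F(u_i(\vartheta))-\sum_{i=0}^{d-1}1_{\{|u_i|>1\}}F(u_i(\vartheta)). \tag{14}$$

We bound the cost of both sums as functions of $\sin^2\vartheta$.

The first sum is an even trigonometric polynomial in $\vartheta$, of degree at most $2kD/d$ and with period $\pi/d$. It is therefore a combination of the functions $\cos(2ld\vartheta)$ with $l\le kD/d^2$. Off a finite set, its cost is at most $E(kD/d^2,d)$.

For the second sum, fix $i$. Apart from at most one point, the set $\{|u_i|>1\}\cap(0,\pi/2)$ is a union of at most three intervals on which $\vartheta-\theta_i$ avoids $\frac\pi2\mathbb Z$. On each of them put $\zeta=\operatorname{arccosh}|u_i|$. By (13) and the identity $\tanh\zeta=\sqrt{1-u_i^{-2}}$, the function $\zeta$ is a word of bounded length in $\sin^2\vartheta$. Moreover,

$$F(u_i)=\sum_{l=0}^kp_l\cosh(2lD\zeta/d)$$

is a combination of at most $2k+1$ exponentials in $\zeta$. By Lemma 8(1), (3) and (4), the $i$th term costs $O(k)$ off a finite set, independently of $D$. So the second sum costs $O(kd)$.

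Finally, compose (14) with $\chi$ and apply Lemma 8(3). ∎

Call $\alpha\in(0,1]$ *admissible* if $E(k,D)\le C_\alpha kD^\alpha$ for all $k$ and $D$. By (12), the exponent $1$ is admissible.

Suppose $\alpha$ is admissible. For large $D$, let $d$ be the largest power of two not exceeding $D^{1/(3-\alpha)}$. Then $d\ge2$ and $d^2\le D$, so Lemma 9 gives

$$E(k,D)\le C_\alpha'\bigl(kd\log d+kDd^{\alpha-2}\bigr)\le C_\alpha''\,kD^{1/(3-\alpha)}\log D.$$

Bounded values of $D$ are covered by (12). So every exponent in $(1/(3-\alpha),1]$ is admissible.

The infimum $\alpha_*$ of the admissible exponents therefore satisfies $\alpha_*\le1/(3-\alpha_*)$. Since $\alpha_*\le1$, this forces

$$\alpha_*\le\frac{3-\sqrt5}2.$$

The function $\cos(2D\theta)$ has $D$ sign changes on $(0,\pi/2)$, and they can be witnessed off any finite set. By Corollary 7, for each $\alpha>(3-\sqrt5)/2$ and each power of two $D$, some equation (1) of degree $O_\alpha(D^\alpha)$ has at least $D$ limit cycles. Since $\mathcal A$ is nondecreasing and $2/(3-\sqrt5)=(3+\sqrt5)/2$, Theorem 2 follows. ∎

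## 7. Proof of Theorem 3

Let $f$ be as in (2), with $Z$ distinct positive zeros. For small $\varepsilon>0$, one of $f\pm\varepsilon$ has at least $Z$ sign changes on $(0,\infty)$. Indeed, each zero of odd multiplicity gives one sign change. For a suitable choice of sign, at least half of the zeros of even multiplicity give two each.

On $(0,\infty)$, each $f_{ij}$ has cost $O(s)$, whatever its degree. Multiply the $r$ factors along a binary tree of depth $\lceil\log_2r\rceil$. By Lemma 8(2), each level multiplies the cost bound by an absolute constant. Hence

$$\operatorname{cost}(f\pm\varepsilon)\le Cksr^{C}.$$

By Corollary 7, some equation (1) of degree $m=O(ksr^C)$ has at least $Z$ limit cycles in $x>0$. In particular, $Z\le\mathcal A(m)$.

To pass to the plane, let $\theta$ be the polar angle of $(u,v)$, and put $x=u^2+v^2$ and $t=2\theta$. Then

$$S=x^m\bigl(A(2\theta)x^2+B(2\theta)x\bigr)$$

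is a polynomial in $(u,v)$ of degree at most $2m+4$. Away from the origin, the orbits of

$$\dot u=-vx^m+uS,\qquad \dot v=ux^m+vS$$

satisfy $dx/dt=Ax^3+Bx^2$. The return map of this field is the second iterate of the increasing period map of (1), so it has the same fixed points. Thus also $Z\le H(2m+5)$.

The same bounds apply to $f(-x)$. So a polynomial bound for either $\mathcal A$ or $H$ bounds the number of real zeros of $f$ by a polynomial in $krs$. ∎
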